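# Capacitated facility location has no compact linear or semidefinite relaxation with bounded integrality gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kolliopoulos and Moysoglou proved that a linear relaxation of metric capacitated facility location with constant integrality gap needs exponentially many constraints, provided it uses only the natural variables. We remove this proviso and determine the exact threshold. With $n$ facilities, $n$ clients and any fixed uniform capacity $U\ge2$, the textbook LP has gap at most $U$, and every extended formulation with a fixed smaller gap has size $2^{\Omega(n)}$. Semidefinite relaxations have the same threshold, with size bound $2^{n^{\Omega(1)}}$. They need such size even for gap $n^{1/23}$. Conversely, we give a semidefinite relaxation of size $2^{O(\sqrt n\log^2 n)}$ whose gap is an absolute constant.

## 1. Introduction

An instance of metric capacitated facility location (CFL) has facilities $i\in F$ with integer capacities $U_i$, and clients $j\in C$ with unit demands. A *solution* is a 0/1 vector $(y,x)$ with $\sum_i x_{ij}=1$ and $\sum_j x_{ij}\le U_iy_i$. Its cost is $f\cdot y+c\cdot x$, where $f,c\ge0$ and $c_{ij}\le c_{ij'}+c_{i'j'}+c_{i'j}$. Write $\mathrm{CFL}(n,U)$ for the case $|F|=|C|=n$ with all capacities equal to $U$.

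An *SDP relaxation of size $r$* is a set
$$\mathcal K=\{(y,x):\ \exists w\ \ (y,x,w)\in\mathcal E,\ \ \mathcal L(y,x,w)\succeq0\}$$
that contains all solutions. Here $\mathcal E$ is an affine subspace and $\mathcal L$ is an affine map into symmetric $r\times r$ matrices. It is an *LP relaxation* if $\mathcal L$ is diagonal. It has *gap at most $\gamma$* if $\inf_{\mathcal K}(f\cdot y+c\cdot x)\ge \mathrm{OPT}(f,c)/\gamma$ for all admissible costs.

This is the model of [KM13, KM15, BFPS]. The relaxation may depend arbitrarily on $F$, $C$ and the capacities, and the costs enter through the objective.

### Previous results

Local search approximates CFL within a factor $5$ [BGG], and within $3$ for uniform capacities [A+]. An, Singh and Svensson [ASS] found the first LP with constant gap, and Kao [Kao] lowered the bound on its gap from $288$ to $9.0927$. That LP has exponential size. The natural remaining question is whether a compact relaxation can have constant gap.

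The known lower bounds against arbitrary constant gaps concern restricted LPs:

- LPs without auxiliary variables [KM13];
- Sherali–Adams relaxations [KM14];
- extended formulations whose auxiliary variables are affine in $x$ once $y$ is fixed [KM15].

To my knowledge, no superpolynomial bound of this kind was known for general LPs or SDPs. Nor was any constant-gap relaxation of subexponential size known.

### New results

**Theorem 1.** Fix an integer $U\ge2$ and $1\le\gamma<U$. Every LP relaxation of $\mathrm{CFL}(n,U)$ with gap at most $\gamma$ has size $2^{\Omega(n)}$. The implied constant depends on $U$ and $\gamma$.

In particular, no LP of size $2^{o(n)}$ has bounded gap for CFL. Both parameters in the theorem are optimal.

- The convex hull of all solutions is the convex hull of at most $2^n$ transportation polytopes. It therefore has an extended formulation of size $2^n n^{O(1)}$.
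- The textbook LP has gap at most $U$. Its value is at least that of the transportation problem with costs $c_{ij}+f_i/U$. Opening the facilities used by an integral optimum of that problem loses at most a factor $U$.

**Theorem 2.** There are absolute constants $c_1,c_2>0$ such that, for $2\le U\le n$ and $0<\eta\le1$, every SDP relaxation of $\mathrm{CFL}(n,U)$ with gap at most $U/(1+\eta)$ has size $r$ satisfying
$$\log_2 r\ \ge\ c_1\sqrt\eta\,(n/U^8)^{1/14}-c_2\log(n/\eta).$$

So for fixed $U$ and $\gamma<U$, gap $\gamma$ requires size $2^{\Omega(n^{1/14})}$. Taking $U=2\lceil n^{1/23}\rceil$ and $\eta=1$ shows that gap $n^{1/23}$ requires size at least $2^{n^{1/22}}$ for large $n$.

The lower bound for SDPs cannot be fully exponential.

**Theorem 3.** For $n\ge2$ facilities, $m$ clients and arbitrary feasible capacities, CFL has an SDP relaxation of size $2^{O(\sqrt n\,\log n\,\log(nm))}$ whose gap is at most an absolute constant.

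For $m=n$, a sufficiently large constant gap thus costs $2^{\Theta(n)}$ with LPs, and between $2^{\Omega(n^{1/14})}$ and $2^{\tilde O(\sqrt n)}$ with SDPs. I do not determine the SDP exponent. As usual in this model, the lower bounds do not apply to algorithms that generate constraints after seeing the costs.

### Sources of the ideas

The hard objectives are two-point metrics, as in [KM13].

Section 3 follows Rothvoss's strategy of hiding a constant-size instance in a random partition [Rot], with an information bound in the spirit of [BM, BP].

Section 4 reduces SDP size to sum-of-squares degree, as in [LRS]. Coordinate-by-coordinate smoothing with a Frobenius-norm potential, and gadgets with exposed terminals, appear in the recent SDP lower bound for matching [OAI]. The smoothing theorem there needs gadget error exponentially small in the alphabet size. Our alphabets are polynomially large, so we prove a version with polynomial dependence.

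Section 5 combines the max-flow step of [ASS] with a degree-$\tilde O(\sqrt n)$ approximation of OR. A similar quadratic saving is used for matching in [KLW].

Throughout, $(t)_i=t(t-1)\cdots(t-i+1)$ and $t^+=\max(t,0)$.

## 2. Two-colour instances

A *system* is a finite set of points of three kinds: *tokens*, *slots* and *depots*.

A *colouring* $a$ makes each point red or blue, so that there is exactly one more red token than red slots. A *plan* $b$ assigns every token to a slot or a depot, with at most one token per slot and at most $U$ per depot. Put
$$\mathrm{val}(a,b)=\#\{\text{red depots used by }b\}+\#\{\text{tokens assigned to a point of the other colour}\}.$$

**Lemma 4.** Suppose $\mathrm{CFL}(n,U)$ has an SDP relaxation of size $r-1$ and gap at most $1/\varepsilon$. For every system with at most $n/(2U)$ points, there are PSD matrices $A(a),B(b)$ of order at most $r$ with
$$\mathrm{val}(a,b)-\varepsilon=\operatorname{tr}(A(a)B(b)),\qquad \operatorname{tr}A(a)\le r,\qquad \operatorname{tr}B(b)\le n.$$
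For an LP relaxation the matrices can be taken diagonal.

*Proof.* Make each token a client, and each slot and depot a facility. Give each slot $U-1$ private clients. This uses at most $n/2$ facilities and $n/2$ clients. Add dummy facilities and dummy clients to reach $n$ of each.

A plan defines a solution. Open the slots, the dummy facilities and the used depots. Assign tokens by the plan, private clients to their slots, and dummy clients to dummy facilities. There is room for the dummy clients because $U\ge2$.

A colouring defines costs. Private clients take the colour of their slot, and dummies are blue. Distances are $0$ within a colour and $1$ across colours. Red depots cost $1$, and all other facilities are free. The solution of $b$ then costs $\mathrm{val}(a,b)$. If there are $s$ red slots, there are $Us+1$ red clients. So no solution costs $0$, and $\mathrm{OPT}\ge1$. Hence the objective is at least $\varepsilon$ on $\mathcal K$.

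Now use the standard factorization argument [Yan, GPT]. Restrict to the affine hull of the lifted feasible set, and compress $\mathcal L$ to its range at a relative interior point. Slater's condition then holds. By duality, the objective minus $\varepsilon$ equals $\operatorname{tr}(A'\mathcal L)+\mu$ on this affine hull, with $A'\succeq0$ and $\mu\ge0$. Take $A(a)=A'\oplus\mu$, and $B(b)=\mathcal L\oplus1$ evaluated at a fixed lift of the solution of $b$.

For the trace bounds (cf. [BDP]), restrict to the span of the ranges of the $A(a)$. Let $\bar A$ maximize the determinant on their convex hull. Replace $A$ by $\bar A^{-1/2}A\bar A^{-1/2}$ and $B$ by $\bar A^{1/2}B\bar A^{1/2}$, so that $\bar A=I$. First-order optimality gives $\operatorname{tr}A(a)\le r$. Also $\operatorname{tr}B(b)=\operatorname{tr}(\bar AB(b))\le\max\mathrm{val}\le n$. In the LP case every step can be done with diagonal matrices. ∎

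## 3. Linear programs: proof of Theorem 1

Put $\varepsilon=1/\gamma>1/U$.

### 3.1 The system

Let $\Omega_D$ consist of $D$ depots and $UD-1$ slots. Each depot *owns* $U$ tokens.

- A subset of $\Omega_D$ is *balanced* if it has $Y$ depots and $UY-1$ slots for some $Y\ge1$.
- A *packet* consists of one depot and $U$ slots.
- A *packing* $b$ is a family of disjoint packets. Its uncovered set $Q(b)\subseteq\Omega_D$ is balanced.

A balanced set $R$ defines a colouring: the red points are $R$ and the tokens owned by its depots. A packing $b$ defines a plan: in each packet the depot's tokens go to the packet's slots, and the tokens of an uncovered depot go to that depot. Thus
$$\mathrm{val}(R,b)=\#\{\text{depots in }R\cap Q(b)\}+\sum_{P\in b}\#\{\text{slots of }P\text{ coloured differently from its depot}\}.$$

The following two *moves* do not change $\mathrm{val}$.

- A *row move* joins $(R,b)$ and $(R\cup P,b)$, where $P\in b$ is disjoint from $R$.
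- A *column move* joins $(R,b)$ and $(R,b\cup\{P\})$, where the packet $P$ is disjoint from $R$ and from the packets of $b$.

The *core* is $\Omega=\Omega_{U+6}$. Let $M(R,b)=\mathrm{val}(R,b)-\varepsilon$ on the core. We first show that $M$ is far from being a sum of nonnegative rank-one matrices that are invariant under moves. We then show that a small LP would nearly give such a decomposition.

### 3.2 Invariant rank-one matrices

**Lemma 5.** Let $p(R,b)=u(R)v(b)$, with $u,v\ge0$, be a matrix on the core that is unchanged by all moves. Put $w(H)=p(H,\emptyset)$. Then either $w$ vanishes on all balanced sets with at most three depots, or $w(H)$ is a constant multiple of $\mathbf 1[H\supseteq H_0]$ for some $H_0\subseteq\Omega$.

*Proof.* Suppose every packet of $b$ lies inside $R$ or is disjoint from $R$. Remove the inside packets from $R$ by row moves, then delete all packets from $b$ by column moves. This gives
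$$u(R)v(b)=w(R\cap Q(b)).\tag{1}$$

Call a set *neutral* if it has exactly $U$ times as many slots as depots. Neutral sets are the disjoint unions of packets, and also the complements of balanced sets.

Assume $w(H_1)>0$, where $H_1$ has at most three depots. Then $v(\emptyset)>0$. Applying (1) to $R=\Omega$ and a packing of $\Omega\setminus H_1$ gives $u(\Omega)>0$. Rescale so that $u(\Omega)=v(\emptyset)=1$. Then $u=w$, and (1) gives $v(b)=w(Q(b))$.

For neutral $Z$ put $\omega(Z)=w(\Omega\setminus Z)$. Apply (1) to $R=\Omega\setminus Z$ and a packing of a neutral set $Z'$. This gives
$$\omega(Z)\,\omega(Z')=\omega(Z\cup Z')\qquad\text{if } Z'=Z\text{ or }Z'\cap Z=\emptyset.$$
So $\omega$ is 0/1-valued. Call $Z$ *good* if $\omega(Z)=1$. Disjoint unions of good sets are good, and so are neutral subsets of good sets. The set $Z_1=\Omega\setminus H_1$ is good and has at least $U+3$ depots.

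Let $G$ be the union of all good sets. We claim that every packet $P\subseteq G$ is good. Process the $U+1$ elements $e\in P$ in turn, constructing one good packet for each as follows.

1. Choose a good packet $P_e\ni e$.
2. Choose a packet $P'\subseteq Z_1$ disjoint from $P_e$, from $P$, and from the packets constructed so far. This is possible because at most $U+2$ packets must be avoided.
3. Replace one element of $P'$, of the same kind as $e$, by $e$. The resulting packet lies in the good set $P'\cup P_e$, so it is good.

The constructed packets are disjoint and cover $P$. Hence $P$ is good.

A neutral set is therefore good exactly when it lies in $G$. Take $H_0=\Omega\setminus G$. ∎

For a matrix $p$ on the core, let $\bar p(Y)$ be the average of $p(H,\emptyset)$ over balanced sets $H$ with $Y$ depots. Define
$$\Lambda(p)=\bar p(1)-\Big(1-\frac1U\Big)\big(\bar p(2)-\bar p(1)\big)+K_1\big(\bar p(1)-2\bar p(2)+\bar p(3)\big).$$
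If $\bar p$ is affine, then $\Lambda(p)$ is its value at $Y=1/U$. Since $\bar M(Y)=Y-\varepsilon$,
$$\Lambda(M)=1/U-\varepsilon<0.$$

**Lemma 6.** For sufficiently large $K_1=K_1(U)$, every matrix $p$ as in Lemma 5 has $\Lambda(p)\ge0$.

*Proof.* By Lemma 5, on $\{1,2,3\}$ the function $\bar p$ is zero or a nonnegative multiple of $(Y)_i(UY-1)_j$. Here $i$ and $j$ count the depots and slots of $H_0$.

If $i+j\le1$, this function is affine and is nonnegative at $1/U$. If $\bar p(2)=0$, then $\bar p(1)=0$ and $\Lambda(p)=K_1\bar p(3)\ge0$.

Otherwise $\bar p$ is a positive multiple of a product of at least two functions of the forms $(Y-l)^+$ and $(UY-1-l)^+$. Each factor is nonnegative, nondecreasing and convex. Each is also positive at $2$ and strictly increasing from $2$ to $3$. The second difference of such a product is strictly positive. There are finitely many pairs $(i,j)$, so one $K_1$ works for all of them. ∎

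Let $\|p\|_1$ be the sum of the absolute values of the entries of $p$. Let $\Delta(p)$ be the sum, over all moves in the core, of the absolute change in $p$. Choose $\zeta>0$ with $\Lambda(M)+\zeta\|M\|_1<0$.

The nonnegative rank-one matrices with $\|p\|_1=1$ and $\Lambda(p)+\zeta\le0$ form a compact set. By Lemma 6, $\Delta$ does not vanish on this set, so it is bounded away from zero there. By homogeneity there is $K_2=K_2(U,\gamma)>0$ such that
$$\Lambda(p)+\zeta\|p\|_1+K_2\Delta(p)\ge0\quad\text{for every nonnegative }p\text{ of rank at most one}.\tag{2}$$

### 3.3 Hiding the core

Use the system $\Omega_{U+6+2N}$, with $N=\Theta(n/U^2)$ chosen so that Lemma 4 applies. An LP of size $r-1$ gives
$$\mathrm{val}(R,b)-\varepsilon=\sum_{t=1}^r u_t(R)v_t(b),\qquad u_t,v_t\ge0.$$

Partition this system's depots and slots into a copy of the core and packets $P_1,\dots,P_N,P'_1,\dots,P'_N$. Apply to the partition a uniformly random permutation of the depots and of the slots. For $R,b$ on the core and $s,s'\in\{0,1\}^N$, put
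$$R^s=R\cup\bigcup_{i:s_i=1}P_i,\qquad b^{s'}=b\cup\{P_1,\dots,P_N\}\cup\{P'_i:s'_i=1\}.$$
Then $\mathrm{val}(R^s,b^{s'})=\mathrm{val}(R,b)$. So for every choice of the permutations, the matrices
$$p_t(R,b)=\mathbb E_s\,u_t(R^s)\cdot\mathbb E_{s'}\,v_t(b^{s'})$$
are nonnegative, have rank at most one, and sum to $M$.

**Lemma 7.** Fix a move starting at $(R,b)$, and let $\mu=M(R,b)$. The expectation, over the permutations, of the sum over $t$ of the absolute change in $p_t$ is at most $\mu\sqrt{8\ln r/(N+1)}$.

*Proof.* Consider a row move with packet $P$. Condition on the positions of $R$, of the other packets of $b$, and of the $P'_i$. Also condition on the *unordered* family $\{P,P_1,\dots,P_N\}$, and number its members in a fixed way. The conditioning determines every $b^{s'}$. By symmetry, the index $I$ of $P$ in the family is uniform.

For $X\in\{0,1\}^{N+1}$ put
$$g_t(X)=u_t\big(R\cup\text{the packets selected by }X\big)\cdot\mathbb E_{s'}v_t(b^{s'}).$$
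Then $\sum_tg_t(X)=\mu$ for every $X$. With $X$ uniform, the change in $p_t$ is $\mathbb E[g_t\mid X_I=1]-\mathbb E[g_t\mid X_I=0]$.

We may assume $\mu>0$. Let $\Theta$ equal $t$ with probability $g_t(X)/\mu$. Since the bits of $X$ are independent, the mutual informations satisfy
$$\sum_i\mathsf I(X_i;\Theta)\le \mathsf I(X;\Theta)\le\ln r.$$
By Pinsker's inequality, the laws of $\Theta$ given $X_i=1$ and given $X_i=0$ are at $\ell_1$-distance at most $\sqrt{8\,\mathsf I(X_i;\Theta)}$. Multiply by $\mu$, average over $i$, and use concavity of the square root.

For a column move, condition instead on the positions of $R$, $b$ and the $P_i$, and on the unordered family $\{P,P'_1,\dots,P'_N\}$. This determines every $R^s$. Let $X$ select the members of the family that are added to $b\cup\{P_1,\dots,P_N\}$. The rest of the argument is identical. ∎

Apply (2) to each $p_t$, sum over $t$, and take expectations. The number of moves in the core depends only on $U$, so
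$$0\le\Lambda(M)+\zeta\|M\|_1+O_{U,\gamma}\big(\sqrt{\ln r/N}\big).$$
The first two terms sum to a negative constant. Hence $\ln r=\Omega(N)=\Omega(n)$, proving Theorem 1. ∎

## 4. Semidefinite programs: proof of Theorem 2

Put $\varepsilon=(1+\eta)/U$. A *vector polynomial* is a polynomial with coefficients in a finite-dimensional Euclidean space.

We show that a small SDP makes $Y-\varepsilon$ close to the squared norm of a low-degree vector polynomial, where $Y$ counts the used red depots. We then extrapolate to $Y=1/U$, as in Section 3.

### 4.1 A smoothing lemma

For $v=1,\dots,g$, let $\mathcal A_v,\mathcal B_v$ be finite sets with uniform probability measure. Let $\Sigma_v$ be an alphabet consisting of $0$ and at most $q$ other letters. For $\sigma\in\Sigma_v$, let $T_{v,\sigma}:L^2(\mathcal A_v)\to L^2(\mathcal B_v)$ be a linear map with nonnegative matrix entries. For $z\in\prod_v\Sigma_v$ put $T_z=\bigotimes_vT_{v,z_v}$. These maps act entrywise on matrix-valued functions.

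**Lemma 8.** Assume $\|T_{v,0}\|\le1$ and $\|T_{v,\sigma}-T_{v,0}\|\le1/(2qg^2)$ for all $v,\sigma$. Let $A$ and $B$ be PSD-valued functions on $\prod\mathcal A_v$ and $\prod\mathcal B_v$, with $\operatorname{tr}A\le r$ and $\operatorname{tr}B\le n$. Put
$$\mathcal F(z)=\mathbb E_b\operatorname{tr}\big((T_zA)(b)\,B(b)\big).$$
For every $d$ there is a vector polynomial $\Psi$ of degree at most $d$ in the indicators $\mathbf 1[z_v=\sigma]$ such that
$$\big|\sqrt{\mathcal F(z)}-\|\Psi(z)\|\big|\le2\sqrt{rn}\;2^{-d/2}\qquad\text{for all }z.$$

*Proof.* We use a case of the Birman–Koplienko–Solomyak inequality. For PSD matrices $C,C'$,
$$\|(C-C')^2\|_F\le\|C^2-C'^2\|_F.\tag{3}$$
To prove it, let $\xi$ be a unit eigenvector of $C-C'$ with eigenvalue $\mu$. Then $\xi^{\mathsf T}(C^2-C'^2)\xi=\mu\,\xi^{\mathsf T}(C+C')\xi$, and $\xi^{\mathsf T}(C+C')\xi\ge|\mu|$. Square and sum over an orthonormal eigenbasis.

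Put $\lambda=2g$. In $\mathbb R^{\Sigma_v}$, with standard basis $(e_\sigma)$, let $e(0)=e_0$ and $e(\sigma)=e_0+\lambda^{-1/2}e_\sigma$ for $\sigma\ne0$.

*One coordinate.* Let $G$ be a PSD-valued function on $\mathcal A_v$, of any order. Define the following functions on $\mathcal B_v$, where $W$ is a block row:
$$C_\sigma=(T_{v,\sigma}G)^{1/2},\qquad W=\big[\,C_0,\ \big(\sqrt\lambda\,(C_\sigma-C_0)\big)_{\sigma\ne0}\,\big],\qquad G'=W^{\mathsf T}W.$$
Since $W(e(\sigma)\otimes I)=C_\sigma$,
$$T_{v,\sigma}G=(e(\sigma)\otimes I)^{\mathsf T}G'(e(\sigma)\otimes I)\quad\text{for all }\sigma\in\Sigma_v.\tag{4}$$
By (3), pointwise on $\mathcal B_v$,
$$\|G'\|_F=\|WW^{\mathsf T}\|_F\le\|T_{v,0}G\|_F+\lambda\sum_{\sigma\ne0}\|(T_{v,\sigma}-T_{v,0})G\|_F.$$
The operator-norm hypotheses now give
$$(\mathbb E\|G'\|_F^2)^{1/2}\le(1+1/g)(\mathbb E\|G\|_F^2)^{1/2}.$$

*All coordinates.* Start from $A$ and apply this step for $v=1,\dots,g$, each time separately for every value of the other variables. The compression in (4) is a fixed linear map on matrices, so it commutes with the operators acting on other coordinates. We obtain a PSD-valued function $Q$ on $\prod\mathcal B_v$ with $\mathbb E\|Q\|_F\le(1+1/g)^gr\le 3r$ and
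$$(T_zA)(b)=(V_z\otimes I)^{\mathsf T}Q(b)(V_z\otimes I),\qquad V_z=\bigotimes_ve(z_v).$$
Thus $\mathcal F(z)$ is the squared norm of the vector
$$\big(Q(b)^{1/2}(V_z\otimes B(b)^{1/2})\big)_b$$
in the Euclidean norm $(\mathbb E_b\|\cdot\|_F^2)^{1/2}$.

Expand $V_z$ using $e(z_v)=e_0+\lambda^{-1/2}\sum_{\sigma\ne0}\mathbf 1[z_v=\sigma]e_\sigma$. Define $\Psi$ by dropping the terms of degree greater than $d$. The dropped part of $V_z$ has squared norm at most $\sum_{l>d}\binom gl\lambda^{-l}\le2^{-d}$. So the dropped part of the whole vector has squared norm at most
$$2^{-d}\,\mathbb E_b\big[\|Q(b)\|_{\rm op}\operatorname{tr}B(b)\big]\le3rn\,2^{-d}.\qquad∎$$

### 4.2 Two gadgets

Fix an integer $h\ge1$.

A *router* with $k$ inputs and $k'$ outputs has $2h-1+k$ slots and $2h-1+k'$ tokens.

- A local colouring, an element of $\mathcal A_v$, makes exactly $h$ slots and $h$ tokens red.
- A local plan, an element of $\mathcal B_v$, lists $k$ distinct slots as the *inputs* and $k'$ distinct tokens as the *outputs*. These points are the *ports*. It also matches the remaining tokens bijectively to the remaining slots.
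- The letter $0$ prescribes that all ports are blue. The letter $(i,o)$ prescribes that input $i$ and output $o$ are the only red ports.

Let $(T_{v,\sigma}G)(b)$ be the average of $G$ over the local colourings that obey $\sigma$ and make every matched pair of $b$ monochromatic.

A *selector* has $2h$ depots. A local colouring makes $h$ of them red, and a local plan chooses one of them. The letters $0$ and $1$ prescribe that the chosen depot is blue and red, respectively. Again $T_{v,\sigma}$ averages over the colourings that obey $\sigma$.

**Lemma 9.** For both gadgets, $\|T_{v,0}\|\le1$ and $\|T_{v,\sigma}-T_{v,0}\|\le2/\sqrt h$.

*Proof.* Choose a uniform local plan and then a uniform colouring among those averaged by $T_{v,0}$. By symmetry this colouring is uniform on $\mathcal A_v$. Jensen's inequality gives $\|T_{v,0}\|\le1$.

For a router and $\sigma=(i,o)$, regard input $i$ and output $o$ as one more matched pair. Condition on the other ports and on the unordered set of $2h$ pairs. The index $I$ of the extra pair is then uniform.

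Let $s\in\{\pm1\}^{2h}$ be uniform subject to $\sum_l s_l=0$. Let $a(s)$ be the colouring whose red points are the pairs with $s_l=1$. Then
$$(T_{v,\sigma}G-T_{v,0}G)(b)=2\,\mathbb E_s[G(a(s))\,s_I].$$
The Gram matrix of the functions $s_l$ has norm $2h/(2h-1)\le2$. Hence $\sum_l(\mathbb E_s[G(a(s))s_l])^2\le2\,\mathbb E_sG(a(s))^2$. The mean square of the displayed difference over $I$ is therefore at most $(4/h)\,\mathbb E_sG(a(s))^2$. After averaging over the conditioning, $a(s)$ is uniform on $\mathcal A_v$. This proves the bound.

For a selector, use the same computation with the depots in place of the pairs. ∎

### 4.3 The system

Let $N=UD$. Take $N$ *pigeons* and $2N-1$ *holes*. There are $N-1$ *slot holes* and $N$ *depot holes*, and the depot holes are divided into $D$ groups of size $U$. Use the following gadgets.

- Each pigeon has a router with one input, and one output for each hole. An extra token, always red, is assigned to its input.
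- Each slot hole has a router with one input for each pigeon, one *spare* input that receives no token, and one output. The output is assigned to an extra slot, always red.
- Each group has a selector.
- Each depot hole has a router with one input for each pigeon, and one output. The output is assigned to the depot chosen by its group's selector.

Finally, assign output $i$ of pigeon $j$ to input $j$ of hole $i$.

Any tuple of local plans now gives a plan. Any tuple of local colourings gives a colouring, because there are $N$ extra red tokens and $N-1$ extra red slots.

There are $g\le4N$ gadgets, each with at most $q=2N$ nonzero letters. Take $h=2^{14}N^6$. By Lemma 9 the hypotheses of Lemma 8 hold. The system has $O(N^7)$ points.

A *configuration* consists of a set $W$ of $Y\ge1$ groups, a set $S$ of $UY-1$ slot holes, and a bijection $\pi$ from the pigeons onto the $N$-element set
$$I(W,S)=\{\text{slot holes outside }S\}\cup\{\text{holes in the groups of }W\}.$$
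It determines a word $z$ as follows.

- Pigeon $j$ has its input and its output $\pi(j)$ red.
- A hole $i\in I(W,S)$ has its input $\pi^{-1}(i)$ and its output red.
- A hole in $S$ has its spare input and its output red.
- The selectors of $W$ have letter $1$.
- All remaining gadgets have letter $0$.

Fix any tuple $b$ of local plans and any colouring averaged in $(T_zA)(b)$. Every token is assigned to a point of its own colour, and exactly $Y$ used depots are red. So for the factorization of Lemma 4,
$$\mathcal F(z)=Y-\varepsilon.$$

Each indicator $\mathbf 1[z_v=\sigma]$ is an affine function of the variables $\mathbf 1[\pi(j)=i]$. Lemma 8 therefore gives a vector polynomial $\Psi$ of degree at most $d$ in these variables such that
$$\big|\sqrt{Y-\varepsilon}-\|\Psi(\pi)\|\big|\le2\sqrt{rn}\;2^{-d/2}\quad\text{for all configurations.}\tag{5}$$

### 4.4 A degree lower bound

**Proposition 10.** Let $1\le d\le\sqrt{\eta D}/16$ and $\delta=\eta/(4U)$. No vector polynomial $\Psi$ of degree at most $d$ satisfies $\big|\|\Psi(\pi)\|^2-(Y-\varepsilon)\big|\le\delta$ for all configurations.

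The first step is to average out the bijection.

**Lemma 11.** Let $2d\le N$, and let $\Psi$ be a vector polynomial of degree at most $d$ in the variables $\mathbf 1[\pi(j)=i]$. There is a vector polynomial $\Phi$ of degree at most $2d$ in the variables $\mathbf 1[i\in I]$ such that, for every set $I$ of $N$ holes,
$$\|\Phi(I)\|^2=\mathbb E_\pi\|\Psi(\pi)\|^2,$$
where $\pi$ is a uniform bijection from the pigeons onto $I$.

*Proof.* Fix $I$. For a $d$-subset $t\subseteq I$, let $E_t$ be conditional expectation given $\pi^{-1}|_t$. Put $\Gamma=\sum_tE_t$. This is a sum of orthogonal projections, so its range is the sum of their ranges. That range contains every polynomial of degree at most $d$.

Let $\Gamma^{-1/2}$ be the inverse square root on this range, and zero on its orthogonal complement. It commutes with the permutations of $I$. Its matrix entry at $(\pi,\pi')$ therefore depends only on $\tau=\pi^{-1}\pi'$. Call this entry $c_\tau$. By relabelling the holes, $c_\tau$ does not depend on $I$.

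Hence $\Psi'(\pi)=\sum_\tau c_\tau\Psi(\pi\tau)$ is a single vector polynomial of degree at most $d$ that equals $\Gamma^{-1/2}\Psi$ for every $I$. Now
$$\mathbb E\|\Psi\|^2=\langle\Psi',\Gamma\Psi'\rangle=\sum_t\mathbb E\|E_t\Psi'\|^2=\frac1{(N)_d}\sum_{\rho:\ \mathrm{holes}(\rho)\subseteq I}\big\|\mathbb E[\Psi'\mid\pi\supseteq\rho]\big\|^2,$$
where $\rho$ ranges over matchings of $d$ pigeons to $d$ holes.

A monomial of $\Psi'$ is the indicator of $\pi\supseteq\rho'$, for a set $\rho'$ of at most $d$ pigeon–hole pairs. Its conditional expectation is $0$ if $\rho\cup\rho'$ is not a matching. Otherwise it equals
$$\mathbf 1[\mathrm{holes}(\rho')\subseteq I]\big/(N-d)_{|\rho'\setminus\rho|}.$$
So $\mathbb E[\Psi'\mid\pi\supseteq\rho]$ is a vector polynomial of degree at most $d$ in the indicators of $I$. Multiply it by $\mathbf 1[\mathrm{holes}(\rho)\subseteq I]/\sqrt{(N)_d}$, and let $\Phi$ be the direct sum of these products over all $\rho$. ∎

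We also need two standard facts.

**Harmonic decomposition** ([FM]; see also Blekherman's theorem in [LPWY]). For $\ell\le k/2$ there is a finite family of multilinear polynomials $\chi$ on $\{0,1\}^k$ with the following two properties.

1. Every polynomial of degree $\ell'\le\ell$ equals, on the cube, a sum $\sum_\chi\chi(x)\varphi_\chi(|x|)$, where the $\varphi_\chi$ are univariate polynomials and $\deg\chi+\deg\varphi_\chi\le\ell'$.
2. For each $0\le t\le k$, the average of $\chi\chi'$ over the slice $|x|=t$ is $0$ if $\chi\ne\chi'$. It is $(t)_i(k-t)_i$ if $\chi=\chi'$ has degree $i$.

**Discrete Markov inequality.** Let $E$ be a real polynomial of degree at most $\ell$, where $\ell^2\le D/4$, and suppose $|E|\le\beta$ on $\{1,\dots,D\}$. Then on $[0,D]$,
$$|E|\le2\beta\qquad\text{and}\qquad|E'|\le4\ell^2\beta/D.\tag{6}$$
Indeed, let $\mu=\max_{[0,D]}|E|$. Markov's inequality gives $|E'|\le2\ell^2\mu/D\le\mu/2$. Every point of $[0,D]$ is within distance $1$ of $\{1,\dots,D\}$, so $\mu\le\beta+\mu/2$.

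*Proof of Proposition 10.* Suppose $\Psi$ exists. Lemma 11 gives $\Phi$ of degree at most $2d$ in the indicators of $W$ and $S$. Apply the harmonic decomposition in each of these two sets of variables:
$$\Phi=\sum_{\chi,\chi'}\chi(W)\,\chi'(S)\,\varphi_{\chi\chi'}(|W|,|S|),\qquad \deg\chi+\deg\chi'+\deg\varphi_{\chi\chi'}\le2d.$$
Write $i=\deg\chi$ and $j=\deg\chi'$. The average of $\|\Phi\|^2$ over $|W|=Y$ and $|S|=UY-1$ is
$$P(Y)=\sum_{\chi,\chi'}(Y)_i(D-Y)_i\,(UY-1)_j(N-UY)_j\,\|\varphi_{\chi\chi'}(Y,UY-1)\|^2.$$
This is a polynomial in $Y$ of degree at most $4d$. On $\{1,\dots,D\}$ every summand is nonnegative, and $|P(Y)-(Y-\varepsilon)|\le\delta$. By (6),
$$P(1/U)\le\frac1U-\varepsilon+2\delta=-\frac\eta{2U}.\tag{7}$$

Let $G$ be the sum of the summands with $i\ge2$. Every other summand is nonnegative at $Y=1/U$: it vanishes there if $j\ge1$, and has only nonnegative factors if $j=0$. So $P(1/U)\ge G(1/U)$.

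The polynomial $G$ is divisible by $Y(Y-1)$. On $\{1,\dots,D\}$ we have $0\le G\le P\le Y$, since $\delta\le\varepsilon$. Thus $G(Y)/Y$ is a polynomial that is bounded by $1$ on these points and vanishes at $Y=1$. The derivative bound in (6) gives
$$|G(1/U)|\le\frac1U\cdot\frac{64d^2}D\le\frac\eta{4U}.$$
This contradicts (7). ∎

### 4.5 Conclusion

Take $D=\lfloor c_0(n/U^8)^{1/7}\rfloor$, with an absolute constant $c_0>0$ small enough that the system has at most $n/(2U)$ points. Take $d=\lfloor\sqrt{\eta D}/16\rfloor$. If $d=0$, the theorem is trivial for suitable $c_1,c_2$.

Otherwise let $\xi=2\sqrt{rn}\,2^{-d/2}$, where the relaxation has size $r-1$. If $\xi\le\eta/(12U\sqrt D)$, then (5) gives
$$\big|\|\Psi\|^2-(Y-\varepsilon)\big|\le\xi(2\sqrt D+\xi)\le\eta/(4U),$$
contradicting Proposition 10. Hence $\xi>\eta/(12U\sqrt D)$, which gives $\log_2r\ge d-O(\log(n/\eta))$. This proves Theorem 2. ∎

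## 5. A subexponential SDP: proof of Theorem 3

We may assume $U_i\le m$. We use the following rounding theorem of Abrams, Meyerson, Munagala and Plotkin [AMMP], which is also the last step of [ASS].

**Rounding with capacity violation.** There is an absolute constant $\kappa\ge1$ with the following property. Take metric costs, real demands $d_j\ge0$ and capacities $U'_i$. Let $y\in[0,1]^F$ and $x\ge0$ satisfy
$$\sum_ix_{ij}=d_j,\qquad x_{ij}\le d_jy_i,\qquad \sum_jx_{ij}\le U'_iy_i.$$
Then one can open a set of facilities, each at most once, and fractionally assign all demand to them, with loads at most $\kappa U'_i$ and cost at most $\kappa(f\cdot y+c\cdot x)$.

### 5.1 The relaxation

Put $\delta=1/(8\kappa nm)$. Let $q(s)$ be the degree-$k$ Chebyshev polynomial evaluated at $(n+1-2s)/(n-1)$, and put
$$p(t)=\int_t^nq(s)^2ds\Big/\int_0^nq(s)^2ds.$$
Then $p(0)=1$ and $p(n)=0$. We have $|q|\le1$ on $[1,n]$ and $q\ge\frac12(1+\sqrt{2/n})^k$ on $[0,\frac12]$. So $p(1)\le\delta$ for some $k=O(\sqrt n\log(nm))$.

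Let $\mathcal C$ be the convex cone of functions on the set of solutions generated by the products $\ell\cdot s(y)^2$, where $s$ is a polynomial of degree at most $k+2$ and
$$\ell\in\Big\{1,\ \ x_{ij},\ \ U_iy_i-\sum_jx_{ij}\Big\}.$$
The relaxation consists of the points $(\bar y,\bar x)=(\tilde{\mathbb E}y,\tilde{\mathbb E}x)$, where $\tilde{\mathbb E}$ is a linear functional with $\tilde{\mathbb E}1=1$ that is nonnegative on $\mathcal C$.

It contains every solution. It is an SDP with one block of order at most $(n+1)^{k+2}$ for each $\ell$, so it has the claimed size.

For functions of $y$, write $\phi\preceq\psi$ if $\psi-\phi$ equals, on $\{0,1\}^n$, a sum of squares of polynomials. All polynomials squared below have degree at most $k+2$. Write $y(S)=\sum_{i\in S}y_i$.

Let $\phi\le\psi$ be affine functions on $[0,1]^n$. Then $\psi-\phi$ is a nonnegative combination of $1$, the $y_i$ and the $1-y_i$, each of which equals its own square on the cube. Moreover, $p(\phi)-p(\psi)$ is a positive multiple of
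$$(\psi-\phi)\int_0^1q\big(\phi+s(\psi-\phi)\big)^2ds.$$
Hence $p(\psi)\preceq p(\phi)$, using squares of polynomials of degree at most $k+1$. For $S\subseteq S'$ and $i\in S$, it follows that
$$0\preceq p(y(S'))\preceq p(y(S))\preceq1,\qquad y_i\,p(y(S))\preceq\delta y_i,\qquad 1-p(y(S))\preceq y(S).\tag{8}$$
For the second relation, use $y_i\,p(y(S))=y_i\,p(1+y(S\setminus\{i\}))$. For the third, add the elements of $S$ one at a time. The drop in $p$ on adding $i$ is $\preceq1$ and is unchanged by multiplication by $y_i$, so it is $\preceq y_i$.

### 5.2 The gap

Extend $c$ to a pseudometric on $F\cup C$ by shortest paths, and truncate it at $\mathrm{OPT}$. This leaves $\mathrm{OPT}$ unchanged and does not increase the value of the relaxation. Fix a feasible $\tilde{\mathbb E}$ and put $Z=f\cdot\bar y+c\cdot\bar x$. Let
$$\tau=1/(4\kappa),\qquad A=\{i:\bar y_i\ge\tau\},\qquad L=F\setminus A.$$

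**Step 1: use the facilities in $A$.** Open $A$, at cost at most $Z/\tau$. Let $g$ be a maximum flow from the clients, each with supply $1$, to $A$, with facility capacities $U_i$ and arc capacities $2\bar x_{ij}$. Then $c\cdot g\le2Z$. If $g$ assigns all demand, we are done, by integrality of the transportation polytope.

Otherwise let $J\subseteq C$ and $K\subseteq A$ be the vertices reachable from the source in the residual network. By maximality of $g$:

- clients outside $J$ are fully assigned to $A\setminus K$;
- facilities in $K$ are saturated by clients of $J$;
- $g_{ij}=2\bar x_{ij}$ for $j\in J$ and $i\in A\setminus K$.

For $j\in J$ put $d_j=1-\sum_{i\in K}g_{ij}$. Below, sums over $j$ run over $J$. We have
$$\sum_{i\in A\setminus K}\bar x_{ij}\le d_j/2,\qquad\sum_jd_j\ge1.\tag{9}$$
The second inequality holds because $\sum_jd_j=|J|-\sum_{i\in K}U_i$ is a positive integer.

**Step 2: a polynomial potential.** Fix $\beta\in\mathbb R_{\ge0}^L$ and a 1-Lipschitz function $\alpha:F\cup C\to\mathbb R_{\ge0}$. Define
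$$S(v,t)=\{i\in L:c(v,i)+\beta_i\le t\},\qquad\varphi(v)=\int_0^{\alpha(v)}p\big(y(S(v,t))\big)\,dt.$$
We have $S(w,t)\subseteq S(v,t+c(v,w))$, and $i\in S(i,t)$ for $i\in L$ and $t\ge\beta_i$. Integrating (8) therefore gives:

- (a) $0\preceq\varphi(v)\preceq\alpha(v)$;
- (b) $\varphi(v)\preceq\varphi(w)+c(v,w)$;
- (c) $y_i\varphi(i)\preceq y_i(\beta_i+\delta\alpha(i))$ for $i\in L$;
- (d) $\alpha(j)-\varphi(j)\preceq\sum_{i\in L}y_i(\alpha(j)-c_{ij}-\beta_i)^+$.

For (b), extend the integral defining $\varphi(v)$ to the upper limit $c(v,w)+\alpha(w)$, and split it at $c(v,w)$.

On solutions we have the identity
$$\sum_jd_j\varphi(j)=\sum_j\sum_{i\in F}x_{ij}\varphi(j)-\sum_j\sum_{i\in K}g_{ij}\varphi(j).$$
We bound its right side from above. In each step the difference lies in $\mathcal C$.

- For $i\in A\setminus K$, bound $x_{ij}\varphi(j)$ by $x_{ij}\alpha(j)$, using (a).
- For $i\in K\cup L$, bound $x_{ij}\varphi(j)$ by $x_{ij}(c_{ij}+\varphi(i))$, using (b). Then bound $\sum_jx_{ij}\varphi(i)$ by $U_iy_i\varphi(i)$.
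- Bound $-g_{ij}\varphi(j)$ by $g_{ij}(c_{ij}-\varphi(i))$, using (b).
- For $i\in K$, the terms in $\varphi(i)$ now total $-U_i(1-y_i)\varphi(i)\preceq0$. For $i\in L$, use (c).

Apply $\tilde{\mathbb E}$ and use (9):
$$\sum_jd_j\tilde{\mathbb E}\varphi(j)\le\frac12\sum_jd_j\alpha(j)+3Z+\sum_{i\in L}U_i\bar y_i\beta_i+\frac{\max\alpha}{8\kappa}.$$
The diameter is at most $\mathrm{OPT}$ and $\sum_jd_j\ge1$, so $\max\alpha\le\sum_jd_j\alpha(j)+\mathrm{OPT}$. Combining this with (d) gives
$$\frac14\sum_jd_j\alpha(j)-\sum_{i\in L}\bar y_i\Big(U_i\beta_i+\sum_jd_j(\alpha(j)-c_{ij}-\beta_i)^+\Big)\le3Z+\frac{\mathrm{OPT}}{8\kappa}.\tag{10}$$

**Step 3: serve the demands $d_j$ from $L$.** Consider the LP
$$\min\ c\cdot x'\quad\text{subject to}\quad\sum_{i\in L}x'_{ij}=\frac{d_j}4,\qquad0\le x'_{ij}\le d_j\bar y_i,\qquad\sum_jx'_{ij}\le U_i\bar y_i.$$
Its dual maximizes the left side of (10) over all $\beta\ge0$ and all real values $\alpha(j)$. We check that nonnegative 1-Lipschitz functions $\alpha$ suffice.

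Taking $\beta=0$ and a large constant $\alpha$ in (10) shows that $\bar y(L)\ge1/4$. For fixed $\beta$, the dual objective is concave in each $\alpha(j)$, with right derivative $d_j\big(\frac14-\bar y(S(j,\alpha(j)))\big)$. It is therefore maximized by
$$\alpha(v)=\min\{t:\bar y(S(v,t))\ge1/4\}.$$
This function is nonnegative and 1-Lipschitz. So (10) bounds the dual, and there is a feasible $x'$ with $c\cdot x'\le3Z+\mathrm{OPT}/(8\kappa)$.

On $L$, the pair $(\bar y/\tau,\,4x')$ satisfies the hypotheses of the rounding theorem with demands $d_j$ and capacities $U'_i=4\tau U_i=U_i/\kappa$. Rounding it serves these demands within the true capacities.

Keep the flow $g$ on $K\times J$ and on the clients outside $J$. Together with the rounded solution, this fractionally assigns all clients to open facilities within their capacities. The assignment can be made integral at no extra cost. Hence
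$$\mathrm{OPT}\le\frac Z\tau+2Z+\kappa\Big(\frac Z\tau+12Z\Big)+\frac{\mathrm{OPT}}2.$$
So $\mathrm{OPT}=O(Z)$, proving Theorem 3. ∎
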